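\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\ev{\operatorname{ev}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\vir{\mathrm{vir}}
\def\der{\mathrm{der}}
\def\h{\hbar}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\z}{\zeta}
\newcommand{\D}{\Delta}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\GM}{{\mathfrak M}}
\newcommand{\GQ}{{\mathfrak Q}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}

\title[Quantum $K$-theory and arc spaces]
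{Quantum $K$-theory, arc spaces \\ and a mirror theorem \\
for all projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a connected complex projective manifold with an arbitrary embedding
\[ X\subset \Pi:=\PP(V_1)\times\dots\times\PP(V_r). \]
Write $K(X)$ for the Grothendieck group of coherent sheaves, and $P_i$ for
the restrictions of the Hopf bundles $\cO(-1)$. The preimage $Y^\circ$ of $X$
in $\prod (V_i\setminus 0)$ is a torsor under $T=(\CC^*)^r$. Its closure
$Y=\Spec A$ in $V=\bigoplus V_i$ is the affine cone over $X$.

An {\em arc} in $Y$ is an $r$-tuple of power series
$y_i(\z)=\sum_{m\ge 0}y_{i,m}\z^m$, with $y_{i,m}\in V_i$, which satisfies
the equations of $Y$. Expanding these equations in powers of $\z$ gives a
presentation of the $\ZZ^r$-graded algebra $A_\infty$ of functions on arcs.
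For $d\in\ZZ^r_{\ge0}$, let
\[ \m_d\subset A_\infty \]
be the ideal generated by the coordinates of the vectors $y_{i,m}$ with
$m<d_i$. It cuts out the arcs $\z^du(\z)=(\z^{d_1}u_1,\dots,\z^{d_r}u_r)$,
where $u$ is again an arc in $Y$.

Give the coordinates of $y_{i,m}$ the {\em weight} $d_i-m$. Each weight
component of $\m_d^j/\m_d^{j+1}$ is a finitely generated $\ZZ^r$-graded
module over the copy of $A$ formed by the functions of $u(0)$. It therefore
defines a coherent sheaf on $X$. Recording the weight by the power of a
variable $q$, we obtain a class $[\m_d^j/\m_d^{j+1}]\in K(X)((q^{-1}))$.
For $j=0$ this is the invertible series
\[ \Gamma=\prod_{m\ge1}\Sym_{q^{-m}}(\Omega_X\oplus\cO^r), \qquad
\text{where}\quad \Sym_x E=\sum_k x^k\,[\Sym^kE]. \]
The subject of this paper is the Hilbert--Samuel series
\begin{equation}\label{I}
I=\sum_d Q^d I_d,\qquad
I_d:=\sum_{j\ge0}\frac{[\m_d^j/\m_d^{j+1}]}{\Gamma}.
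\end{equation}
For $X=\Pi=\CC P^{N-1}$ it gives $I_d=\prod_{m=1}^d(1-Pq^m)^{-N}$.

\medskip

Now let $X_{g,n,d}$ be the moduli space of stable maps, with Lee's virtual
structure sheaf $\cO^\vir$ \cite{L} and cotangent line bundles $L_i$. Let
$\tau(q)$ be a $Q$-series with coefficients in $K(X)[q^{\pm1}]$ and no constant
term in $Q$. The $J$-function of permutation-equivariant quantum K-theory is
\begin{equation}\label{J}
\cJ(\tau)=1-q+\tau(q)+\sum_{k,d}Q^d\,\ev_{1*}\Big(X_{0,1+k,d};\
\frac{\cO^\vir}{1-qL_1}\prod_{i=2}^{k+1}\ev_i^*\tau(L_i)\Big)^{S_k}.
\end{equation}
Here the coefficients of $\tau$ are represented by perfect complexes, and $S_k$
permutes the factors with Koszul signs. The result depends only on the classes of
these complexes (see \cite{G2}). The coefficients of the last sum are
rational functions of $q$, regular at $0$ and vanishing at $\infty$. So
$1-q+\tau$ is the {\em Laurent polynomial part} of $\cJ(\tau)$.

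\medskip

{\bf Theorem 1.} {\em For every $X\subset\Pi$, each summand of $I_d$ is a
Laurent polynomial in $q$, and the sum converges in $K(X)((q))$ to a rational
function. If $1-q+\mu$ denotes the Laurent polynomial part of $(1-q)I$, then}
\[ (1-q)\,I\ =\ \cJ(\mu). \]

\medskip

The same series $\mu$ governs all genera. Let $F^0_{g,n}(\tau)$ be the
generating function of genus $g$ quantum K-invariants with $n\ge1$ fixed inputs
and any number of permutable inputs $\tau$ (see Section $3.1$).

\medskip

{\bf Theorem 2.} {\em For every $X\subset\Pi$, the spaces of stable quasimaps
to $X$ carry virtual structure sheaves, which agree with Lee's where there are
no base points. For $(g,n)\ne(0,1)$ their generating functions satisfy}
\[ F^\infty_{g,n}(\tau)=F^0_{g,n}(\tau+\mu). \]

\medskip

{\bf Remarks.} (1) Mirror theorems of this shape go back to Givental's theorem
for complete intersections \cite{G1} and its K-theoretic version \cite{GT}.
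Quasimap theory \cite{CKM, CK} extends them to GIT quotients of affine
varieties. The wall-crossing formula in that generality is due to Zhou \cite{Z}
in cohomology and to Zhang and Zhou \cite{ZZ} in K-theory. In all this work the
affine variety must be a local complete intersection, because otherwise the
natural obstruction theory of quasimaps is not perfect. This excludes most
cones $Y$. Theorems $1$ and $2$ impose no condition on $Y$, and no positivity,
convexity or symmetry on $X$.

(2) Givental and Lee \cite{GL} computed $\cJ(0)$ for complete flags from line
bundles on quasimap spaces, and found the finite-difference Toda lattice.
Their conjecture for $G/B$ was proved in simply-laced types by Braverman and
Finkelberg \cite{BF}; see also \cite{qT}. Following \cite{G0}, they regarded
their generating function heuristically as an object of the semi-infinite
K-theory of the loop space. For flag manifolds this picture became a theorem
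through \cite{BF} and Kato's work \cite{K}. For toric complete intersections it
was developed in cohomology by Iritani \cite{Ir}. Theorem $1$ gives it an exact
form for every projective manifold.

(3) The definition (\ref{I}) involves no moduli space and no virtual class,
only the equations of $X$. Obstructions enter through the failure of the
modules $\m_d^j/\m_d^{j+1}$ to be flat over the space of arcs $u(\z)$.
We do not claim a closed formula for $I_d$ in general.

(4) One value of $\cJ$ need not determine the others. In Section $5$ we extend
Theorem $1$ to Hilbert--Samuel series of modules. These determine recursively
{\em all} genus $0$ quantum K-invariants of $X$ with algebraic inputs. For a
class of Fano manifolds, the cohomological $J$-function is simply the leading
term of $I$ (Section $4.2$).

(5) Two ideas are borrowed. The finite-dimensional models of Section $1$ are
those of Grinberg, Kazhdan and Drinfeld \cite{GK, D1, D2}; their locality along
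a curve is in the spirit of Kapranov and Vasserot \cite{KV}. In Section $3$ we
cross a wall through the Artin stack lying on it, using the weight argument of
Teleman \cite{T} and Halpern-Leistner \cite{HL}. This stack, and its use for
wall-crossing, appear in the work of Stephens \cite{S}. The new step is to
truncate the derived structure of a quasimap space {\em only near the base
points}, and to keep it along the rest of the curve.

(6) Sections $1$ and $2$ construct the virtual structure sheaves. Section $3$
proves a wall-crossing formula using only three of their formal properties.
Section $4$ identifies the wall-crossing terms with (\ref{I}), which completes
the proofs of Theorems $1$ and $2$, and gives examples.

\section{Local models}

{\bf 1.1.} A {\em quasimap} of degree $d$ is a map $f:C\to[Y/T]$ from a
connected marked nodal curve. It is given by line bundles of degrees $d_i$ and
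$V_i$-valued sections $y_i$ of them, subject to the equations of $Y$. The points
where some $y_i$ vanishes are the {\em base points}. They must be finite in
number and distinct from the {\em special} points (nodes and markings). The
{\em length} of a base point $p$ is $\sum_i\operatorname{ord}_p y_i$.

Let $\GM$ be the smooth Artin stack of marked nodal curves, with universal
curve $\pi:\cC\to\GM$. Let $\GQ$ be the derived stack of all quasimaps, an open
substack of the derived mapping stack over $\GM$. On stable maps, its structure
sheaf represents Lee's class \cite{MR}. At base points it is in general
unbounded, and has no class in K-theory.

Fibre products and pull-backs are derived unless we say otherwise. The
constructions of Sections $1$ and $2$ commute with smooth base change on $\GM$,
so we may treat $\GM$ as a scheme.

\medskip

{\bf 1.2.} Call a finite set $H$ of multihomogeneous polynomials on $V$
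{\em admissible} if it contains a nonzero linear form $x_i$ on each $V_i$, and
the affine variety $X_H=\{h\ne0\ \text{for all}\ h\in H\}\subset X$ has an
\'etale map $\xi$ to an affine space $\Af^\nu$. Unions of admissible sets are
admissible, and every finite subset of $X$ lies in some $X_H$.

Let $\GQ_H\subset\GQ$ be the open substack where each $h(y)$ has finitely many
zeros, none of them special. These substacks cover $\GQ$, and
$\GQ_H\cap\GQ_{H'}=\GQ_{H\cup H'}$.

Let $S_H\to\GM$ be the smooth scheme of collections of effective divisors
$D_h$, $h\in H$, disjoint from the special points. Put $D=\sum D_h$. The
divisors define a map from the universal curve over $S_H$ to
$[\Af^H/(\CC^*)^H]$. The polynomials define a map from $[Y/T]$ to the same
stack, which is affine since $T\to(\CC^*)^H$ is injective. Their fibre product
$\cY_H$ is a derived scheme, affine over the curve. {\em Off $D$ it is the
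trivial family with fibre $X_H$.}

Then $\GQ_H$ is the derived scheme of sections of $\cY_H$ over the fibres of
$\cC\to S_H$. Let $\cZ_H^\der$ be the derived scheme of sections over the
formal neighbourhood of $D$, that is, the limit of the Weil restrictions along
$mD\to S_H$. It is affine over $S_H$. We call its classical truncation $\cZ_H$
the {\em local model}. There are maps
\[ \GQ_H\longrightarrow\cZ_H^\der\longleftarrow\cZ_H, \]
which are functorial for inclusions $H\subset H'$.

\'Etale locally on $S_H$ we can choose relative coordinates near the points of
$D$. They make $S_H$ \'etale over a product of $\GM$ with spaces of monic
polynomials. They also identify $\cZ_H$ with the pull-back of a product of local
models for the curve $\Af^1$. In particular, {\em $\cZ_H$ is flat over $\GM$}.

\medskip

{\bf Proposition 1} (cf.\ \cite{D2}){\bf .} {\em Locally on $S_H$ we have
$\cZ_H\cong N\times\Af^\infty$, where $N$ is an affine scheme of finite type
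and $\Af^\infty=\varprojlim\Af^a$.}

\medskip

{\em Proof.} Locally on $S_H$, the divisor $D$ has an equation $w$ in an affine
neighbourhood $U$. For an ordinary algebra $R$ over $S_H$, let $\hat\cO_R$ be the
$w$-adic completion of $\cO(U)\otimes R$. It has no $w$-torsion. Hence
$\cZ_H(R)$ is the set of $\cO(U)$-algebra maps $B\to\hat\cO_R$, where $B$ is the
image of the classical coordinate ring of $\cY_H|_U$ in its localization at $w$.

Multiplying $\xi$ by a power of $w$, we may assume $\xi\in B^\nu$. The algebra
$B[w^{-1}]$ is \'etale over $\cO(U)[w^{-1},\xi]$. So it has a presentation with
generators $\eta_1,\dots,\eta_l$ and relations $F_1,\dots,F_l$ whose Jacobian
matrix $F_\eta$ is invertible \cite[Tag 00U9]{St}. We rescale by powers of $w$,
and add further generators with one relation each. In this way we arrange that
the $\eta_i$ lie in $B$ and generate it, and that $F$ has coefficients in
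$\cO(U)$. Then
\[ \cZ_H(R)=\{(\xi,\eta)\in\hat\cO_R^{\,\nu+l}:\ F(\xi,\eta)=0\}, \]
and the ideal $(F,\det F_\eta)$ contains some power $w^c$.

Put $M=2c+1$. {\em If $F(\xi,\eta_0)\equiv0\bmod w^M$, there is a unique
$\eta\equiv\eta_0\bmod w^{c+1}$ with $F(\xi,\eta)=0$.} Indeed,
$\det F_\eta(\xi,\eta_0)$ divides $w^c$, so $G=w^cF_\eta(\xi,\eta_0)^{-1}$ has
entries in $\hat\cO_R$. For $\eta=\eta_0+w^{c+1}v$ the equation becomes
\[ v=-G\,\big(w^{-M}F(\xi,\eta_0)+w\,E(v)\big), \]
where $E$ is a polynomial map over $\hat\cO_R$. The right side is a $w$-adic
contraction.

Consequently the additive group $(w^M\hat\cO)^\nu\cong\Af^\infty$ acts on
$\cZ_H$, by translating $\xi$ and correcting $\eta$. Choose a linear splitting
of $\hat\cO\to\hat\cO/w^M$, and let $N\subset\cZ_H$ be the locus where $\xi$
lies in its image. Then $\cZ_H\cong N\times\Af^\infty$. Finally, reduction
modulo $w^M$ and the same correction procedure make $N$ a retract of the scheme
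of solutions of $F=0$ modulo $w^M$. That scheme has finite type. \qed

\medskip

We write $N_a=N\times\Af^a$. Every finitely presented module on $\cZ_H$ is
locally the flat pull-back of a coherent sheaf on some $N_a$.

\medskip

{\bf Lemma 1.} {\em Let $H\subset H'$, and let $f$ be a closed point of
$\GQ_{H'}$. The cotangent complexes of $\cZ^\der_{H'}\to\cZ^\der_H$ and of
$\cZ_{H'}\to\cZ_H$ have fibres at $f$ concentrated in degree $0$. The maps
$\cZ_{H'}\to N_a$ are flat near $f$. If $f$ has no base points, the assertion
about cotangent complexes also holds for $\cZ^\der_{H'}\to\GM$ and
$\cZ_{H'}\to\GM$.}

\medskip

{\em Proof.} Over a local Artinian derived ring, the divisors $D_h$ are
determined by the germs of the map. So the formal completion of $\cZ_H^\der$ at
$f$ classifies deformations of $C$ together with the formal germs of $f$ at
the points of $D$. Passing from $H'$ to $H$ forgets finitely many germs. None of
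them is at a base point, so they are germs of maps to the smooth variety $X$.
Thus the map of completions is formally smooth. This proves the claim for
$\cZ^\der$, and gives the Artinian lifting property for $\cZ_{H'}\to\cZ_H$
at $f$.

The composite $\cZ_{H'}\to N_a$ factors through a finite level $N'_b$ of
$\cZ_{H'}$. Artinian points of $N'_b$ lift to $\cZ_{H'}$, so $N'_b\to N_a$ is
smooth at $f$. This proves flatness. It also shows that the fibre of
$\LL_{\cZ_{H'}/N_a}$ lies in degree $0$, and we pass to the colimit over $a$.
Without base points, the same argument applies to the map that forgets all the
germs. \qed

\section{Virtual structure sheaves}

{\bf 2.1.} Put
\[ \GQ_H^\vir:=\GQ_H\times_{\cZ_H^\der}\cZ_H . \]
It has the same classical truncation as $\GQ_H$.

\medskip

{\bf Proposition 2.} {\em The maps $\GQ_H^\vir\to N_a$ are quasi-smooth.}

\medskip

{\em Proof.} Let $E$ be the pull-back of $\LL_{\cY_H/\cC}$ by the universal
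section, and let $\omega$ be the relative dualizing sheaf. By the usual formula
for Weil restrictions, the cotangent complexes over $S_H$ of $\GQ_H$ and of
$\cZ_H^\der$ are, on $\GQ_H$,
\[ R\pi_*(E\otimes\omega)[1]\qquad\text{and}\qquad
R\pi_*\big(E\otimes\omega(\infty D)/\omega\big). \]
The map between them is the connecting map. Off $D$ we have $E=f^*\Omega_X$.
Hence
\begin{equation}\label{cot}
\LL_{\GQ_H/\cZ^\der_H}=R\Gamma(C\setminus D,\ f^*\Omega_X\otimes\omega)[1].
\end{equation}
This complex has Tor-amplitude $[-1,0]$, and it pulls back to
$\LL_{\GQ_H^\vir/\cZ_H}$. Since $\LL_{\cZ_H/N_a}$ is a free module, the complex
$\LL=\LL_{\GQ^\vir_H/N_a}$ has Tor-amplitude $[-1,0]$ as well.

Restrict everything to the classical truncation of $\GQ_H$, which is locally of
finite type. Then $H^0(\LL)$ is coherent, and $H^{-1}(\LL)$ is the kernel of the
composite
\[ H^{-1}(\LL_{\GQ_H/\cZ_H^\der})\to\Omega_{\cZ_H/S_H}\to\Omega_{\cZ_H/N_a}. \]
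The kernel of the first map is a quotient of $H^{-1}(\LL_{\GQ_H/S_H})$. The
kernel of the second is a quotient of $\Omega_{N_a/S_H}$. Both are coherent.
So the restriction of $\LL$ is perfect, and hence so is $\LL$. A map with a
perfect cotangent complex in degrees $[-1,0]$, which is finitely presented on
classical truncations, is quasi-smooth \cite[7.4.3.18]{Lu}, \cite{KR}. \qed

\medskip

Thus $\GQ^\vir_H$ is locally the derived zero locus of finitely many functions
on a scheme smooth over $N_a$. It follows that finitely presented modules on
$\cZ_H$ pull back to complexes with bounded coherent cohomology.

\medskip

{\bf 2.2.} For $H\subset H'$, consider the map from $\GQ^\vir_{H'}$ to the part
of $\GQ_H^\vir$ over $\GQ_{H'}$. Its cotangent complex is, up to shift, the cone
of
\[ \LL_{\cZ^\der_{H'}/\cZ^\der_H}\to\LL_{\cZ_{H'}/\cZ_H}. \]
By Lemma $1$, at a closed point both complexes reduce to the fibre of
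$\Omega_{\cZ_{H'}/\cZ_H}$, so the cone has zero fibre. The map is also an
isomorphism on classical truncations. Hence it is an equivalence, and
the $\GQ_H^\vir$ glue.

More generally, call a family of finitely presented modules $\cF_H$ on $\cZ_H$
{\em compatible} if, near $\GQ_{H'}$, the module $\cF_{H'}$ is identified with
the ordinary pull-back of $\cF_H$, transitively in $H\subset H'$. By the flatness
in Lemma $1$, that pull-back is also the derived one. So the pull-backs of the
$\cF_H$ to $\GQ_H^\vir$ glue. Their direct image is a complex $\cF^\vir$ on $\GQ$
with bounded coherent cohomology. Short exact sequences of compatible families
give exact triangles.

The {\em virtual structure sheaf} is $\cO^\vir$, the complex obtained from
$\cF_H=\cO_{\cZ_H}$.

\medskip

{\bf Proposition 3.} {\em The complex $\cV=\cO^\vir$ has the following
properties.

{\em (V1)} It has bounded coherent cohomology, locally on $\GQ$, and is
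equivariant under renumbering the markings.

{\em (V2)} On quasimaps without base points it is the structure sheaf of $\GQ$.

{\em (V3)} Its pull-back by the gluing map
$\GQ_{g,n+k}\times_{X^k}(\GQ_{0,1})^k\to\GQ_{g,n}$ is the exterior product of
the complexes $\cV$ on the factors, equivariantly under permutations.}

\medskip

{\em Proof.} We have just seen (V1). For (V2), repeat the gluing argument with
$\GM$ in place of both $\cZ_H^\der$ and $\cZ_H$, using the last part of
Lemma $1$.

For (V3), make the base change from $\GM_{g,n}$ to
$\GM_{g,n+k}\times(\GM_{0,1})^k$. A map from a glued curve is a collection of
maps which agree at the nodes, so $\GQ$ becomes the indicated fibre product.
The divisor $D$ avoids the nodes, so $\cZ^\der_H$ becomes the product of the
schemes $\cZ_H^\der$ for the pieces. Since $\cZ_H$ is flat over $\GM$, its base
change is classical, and is the product of the local models. These
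identifications are functorial in $H$. \qed

\section{Tails and wall-crossing}

In this section $\cV$ is any system of complexes satisfying (V1)--(V3).

\medskip

{\bf 3.1.} Put $|d|=\sum d_i$. A smooth rational component is a {\em tail} if it
has one special point, and a {\em bridge} if it has two. For $e\ge0$, let
$QM^e\subset\GQ$ be the open substack where
\begin{itemize}
\item base points have length $\le e$,
\item tails have total degree $>e$,
\item bridges have positive total degree.
\end{itemize}
We always have at least one marking. The stacks $QM^e_{g,n,d}$ are proper and
Deligne--Mumford, being closed in the spaces of $(1/e)$-stable quasimaps to $\Pi$
\cite{CKM}. For $e=0$ they are the spaces of stable maps. For $e\ge|d|$ they are
the spaces of {\em stable quasimaps}, and do not depend on $e$.

Fix $g$, $n\ge1$, and $\Phi=\prod_{i\le n}\ev_i^*(\phi_i)L_i^{m_i}$ with
$\phi_i\in K(X)$. Define
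\begin{equation}\label{F}
F^e(\tau)=\sum_{k,d}Q^d\ev_{1*}\Big(QM^e_{g,n+k,d};\
\cV\,\Phi\prod_{i=n+1}^{n+k}\ev_i^*\tau(L_i)\Big)^{S_k}.
\end{equation}
The series $\tau$ may involve further variables, treated in the same way as $Q$.
By (V2), $F^0$ is the generating function of quantum K-theory. We write
$F^\infty$ for the limit as $e\to\infty$. Substituting a sum $\tau+\tau'$ in
(\ref{F}) produces the sum over $k,k'$ of the $S_k\times S_{k'}$-invariant
correlators with $k$ inputs $\tau$ and $k'$ inputs $\tau'$.

\medskip

{\bf 3.2.} Let $Z_d$ be the derived scheme of degree $d$ quasimaps from the
parameterized line $\CC P^1=\Af^1_\z\cup\infty$, marked at $\infty$. Its points
are polynomial arcs, with $\deg y_i\le d_i$ and leading coefficients in
$Y^\circ$, taken modulo $T$. The evaluation $\ev:Z_d\to X$ at $\infty$ is affine.
Rotation of the line gives the coefficients the weights $d_i-m\ge0$ of the
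Introduction, and the functions of weight $0$ come from $X$. So each weight
component of $\ev_*\cV$ has a class in $K(X)$, and we obtain a character
\[ \chi_d(q)\in K(X)((q)),\qquad \chi_0=1. \]

Let $d\ne0$. The stack of irreducible quasimaps in $\GQ_{0,1,d}$ is the quotient
$\cT_d$ of $Z_d$ by the affine group of the line. Translations act freely.
Locally over $X$, a slice is given by requiring the roots of $\prod x_i(y_i)$ to
sum to zero. Thus $\cT_d=[\bar Z_d/\CC^*]$, where $\bar Z_d$ is a cone over $X$,
and $Z_d\to\bar Z_d$ is an affine line bundle with a coordinate of weight $1$.
Functions of weight $j$ on $\bar Z_d$ are sections of $L^j$ on $\cT_d$.

The vertex of the cone consists of the quasimaps with a base point of length
$|d|$. Its complement defines $\cT_d^+=QM^{|d|-1}_{0,1,d}$. Put
\[ \theta_{d,j}=\ev_*(\cT_d;\cV L^j),\qquad
\theta^+_{d,j}=\ev_*(\cT^+_d;\cV L^j). \]
Then $\sum_j q^j\theta_{d,j}=(1-q)\chi_d$. We have $\theta_{d,j}=0$ for $j\ll0$.
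By Serre's vanishing theorem, $\theta_{d,j}=\theta^+_{d,j}$ for $j\gg0$. Hence
\begin{equation}\label{mu}
\mu_d(q):=(1-q)\chi_d-\sum_{j\ge0}q^j\theta^+_{d,j}
\end{equation}
is a Laurent polynomial. We write $\mu^{(e)}=\sum_{|d|=e}Q^d\mu_d$ and, for
the rest of this section, $\mu=\sum_{e\ge1}\mu^{(e)}$.

\medskip

{\bf 3.3.} Fix $e\ge1$, and assume $(g,n,|d|)\ne(0,1,e)$. Let $W$ be the Artin
stack defined in the same way as $QM^e$, except that tails of degree exactly $e$
are allowed. It contains $QM^{e-1}$ and $QM^e$ as open substacks.

Consider the smooth stack of marked curves with $r$ line bundles whose degrees
satisfy the conditions defining $W$. In it, the curves with a tail of degree $e$
form a normal crossing divisor $\D$, with one branch for each such tail.
We have $QM^e=W\setminus\D$.

Contracting the tails of degree $e$ to base points of length $e$ gives a map of
classical stacks $c:W\to QM^e$ (see \cite{CK}). It is the identity on $QM^e$, and
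it preserves the maps $\ev_i$ and the bundles $L_i$.

\medskip

{\bf Lemma 2.} {\em Let $X=\Pi$, and let $f\in QM^e$ have exactly $k$ base
points of length $e$. There are an affine \'etale neighbourhood $U$ of $f$,
functions $z_{l\alpha}$ on $U$ for $1\le l\le k$, and positive integers
$j_{l\alpha}$, such that
\[ c^{-1}(U)=[\Spec B/(\CC^*)^k],\qquad
B=\cO(U)[s_l,z'_{l\alpha}]/(z_{l\alpha}-s_l^{j_{l\alpha}}z'_{l\alpha}). \]
The $l$-th factor $\CC^*$ acts on $s_l$ with weight $-1$ and on $z'_{l\alpha}$
with weight $j_{l\alpha}$. The divisor $\D$ is given by $\prod s_l=0$. The
complement of $QM^{e-1}$ is the union over $l$ of the loci
$\{z'_{l\alpha}=0\ \text{for all}\ \alpha\}$.}

\medskip

{\em Proof.} The $k$ points are treated independently, so consider one of them,
$p$. Choose linear forms $x_i$ such that $x_i(y_i)$ has finitely many zeros, none
of them special, and vanishes at $p$ to the same order $\delta_i$ as $y_i$. Then
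$\sum\delta_i=e$.

After \'etale localization there is a relative coordinate $\z$ near $p$. The
nearby zeros of $x_i(y_i)$ are the roots of a monic polynomial $w_i(\z)$ of
degree $\delta_i$. We translate $\z$ so that the roots of $\prod w_i$ sum to
zero. Near $p$,
\[ y_i/x_i(y_i)=(\text{regular part})+b_i(\z)/w_i(\z), \]
where $b_i$ is a polynomial of degree $<\delta_i$ with values in $\ker x_i$.
Give the coefficients of $\z^{\delta_i-j}$ in $w_i$ and $b_i$ the weight $j$. Let
$z_\alpha$ be homogeneous linear coordinates, of weights $j_\alpha$, on the vector
space of all such normalized data $(w_i,b_i)$. They vanish exactly where there is
a base point of length $e$ near $p$. Shrink $U$ so that all base points of length
$e$ arise from the $k$ chosen points.

If a point of $c^{-1}(U)$ has a tail over this neighbourhood, all $e$ zeros lie
on the tail, away from the node. A versal family of curves with such a tail is
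the blow-up of its contraction along $\z-\sigma=s=0$, where $s$ smooths the node.
The coordinate $\eta=(\z-\sigma)/s$ on the tail is defined up to affine changes.
Requiring the roots to sum to zero in $\eta$ too forces $\sigma=0$, and leaves
only the rescalings of $(s,\eta)$. Then $w_i(\z)=s^{\delta_i}w_i'(\eta)$, with
$w'_i$ monic.

On the blown-up family, $y_i/x_i(y_i)$ is uniquely the sum of a principal part
$b'_i(\eta)/w'_i(\eta)$ and a regular function. The latter descends to the
contraction. Hence $b_i(\z)=s^{\delta_i}b'_i(\eta)$, and altogether
$z_\alpha=s^{j_\alpha}z'_\alpha$.

Conversely, given $(s,z')$ satisfying these equations, the same formulas define
the curve $\z=s\eta$, its divisors and its sections. The two constructions are
inverse to each other. There is a base point of length $e$ exactly when
$z'=0$. \qed

\medskip

{\bf Lemma 3.} {\em Let $X$ be arbitrary, and let $E$ be a complex on $W$ with
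bounded coherent cohomology. Then $\ev_{1*}E$ has bounded coherent cohomology.
For $m\gg0$ the restriction maps
\[ \ev_{1*}(W;E(m\D))\to\ev_{1*}(QM^e;E), \]
\[ \ev_{1*}(W;E(-m\D))\to\ev_{1*}(QM^{e-1};E(-m\D)) \]
are isomorphisms. The bound on $m$ does not change when $E$ is tensored with
vector bundles pulled back by $c$.}

\medskip

{\em Proof.} We may take $E$ to be a coherent sheaf on the classical stack.
Pushing it forward, we may take $X=\Pi$. Since $QM^e$ is proper, it suffices to
prove the assertions for $Rc_*$, and this can be done in the charts of Lemma $2$.

There $E$ is a finitely generated $\ZZ^k$-graded $B$-module, and $Rc_*E(m\D)$ is
its component of weight $(-m,\dots,-m)$. This component is finite over $\cO(U)$.
The kernel and cokernel of $s_l$ are finite over $B/s_l$, so their $l$-th weights
are bounded below. Thus multiplication by $s_l$ is bijective in very negative
$l$-th weights. This gives the first isomorphism.

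The local cohomology of $E$ along $(z'_{l\alpha})_\alpha$ has $l$-th weights
bounded above. This is clear for finite free modules over the polynomial ring
$\cO(U)[s,z']$, and follows for $E$ by taking a resolution. The \v Cech complexes
for the other values of $l$ preserve the $l$-th weight. The Mayer--Vietoris
sequence now gives the second isomorphism. \qed

\medskip

{\bf 3.4. Proposition 4.} {\em For $e\ge1$,
\[ F^e(\tau)=F^{e-1}(\tau+\mu^{(e)})-\epsilon^e. \]
Here $\epsilon^e=0$ unless $(g,n)=(0,1)$. In that case $\epsilon^e$ is the sum
of the terms of $F^{e-1}$ with $k=0$ and $|d|=e$, which do not involve $\tau$.}

\medskip

{\em Proof.} Define $G(\tau,m)$ and $G^+(\tau,m)$ by the formula (\ref{F}), with
$W$ and $QM^{e-1}$ respectively in place of $QM^e$, and with an extra factor
$\cO(m\D)$. In both we omit the terms with $(g,n+k,|d|)=(0,1,e)$. Thus
$G^+(\tau,0)=F^{e-1}(\tau)-\epsilon^e$.

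Let $\D_k$ be the smooth stack of curves with an ordered choice of $k$ branches
of $\D$. It is finite over the ambient stack. Let $N_1,\dots,N_k$ be the normal
line bundles of the branches. For $m>0$, filter $\cO(m\D)$ by the total order of
pole. The associated graded sheaf is the sum over $k\ge0$ of the
$S_k$-invariants in the direct image from $\D_k$ of
\[ \bigotimes_{l=1}^k\,(N_l\oplus\dots\oplus N_l^m). \]
The sheaf $\cO(-m\D)$ is resolved by the complex which is locally the tensor
product, over the branches $s=0$, of the complexes $\cO\to\cO/s^m$. Filter it by
degree and by order of vanishing. This gives the same description, with the
$l$-th factor replaced by
$(\cO\oplus N_l^{-1}\oplus\dots\oplus N_l^{1-m})[-1]$.

Pull these filtrations back to $W$ and tensor them with $\cV$. The preimage of
$\D_k$ is the disjoint union of the fibre products of $W_{g,n+k}$ with $k$ stacks
$\cT_d$, $|d|=e$, over $X^k$. On it $N_l^{-1}$ is the product of the two
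cotangent lines at the $l$-th node. By (V3) and the projection formula,
integration over a tail turns $N_l^{-j}$ into the input $q^j\theta_j$ at the new
marking, where $\theta_j=\sum_{|d|=e}Q^d\theta_{d,j}$. Therefore
\[ G(\tau,m)=G\Big(\tau+\sum_{j=-m}^{-1}q^j\theta_j,\,0\Big),\qquad
G(\tau,-m)=G\Big(\tau-\sum_{j=0}^{m-1}q^j\theta_j,\,0\Big). \]
The omitted terms cause no discrepancy, because $W_{0,2,0}$ is empty. The same
identities hold for $G^+$, with $\theta_j^+$ in place of $\theta_j$.

Work modulo a fixed power of the ideal generated by the variables. Only
finitely many moduli spaces then occur, so one large $m$ serves in Lemma $3$ for
all inputs. Put $\tau'=\tau+\sum_{j=-m}^{m-1}q^j\theta_j$. We get
\[ F^e(\tau)=G(\tau,m)=G(\tau',-m)=G^+(\tau',-m)
=G^+\Big(\tau'-\sum_{j=0}^{m-1}q^j\theta_j^+,\,0\Big). \]
By (\ref{mu}), the last input equals $\tau+\mu^{(e)}$ for large $m$. \qed

\medskip

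{\bf Proposition 5.} {\em We have $F^\infty(\tau)=F^0(\tau+\mu)$ for
$(g,n)\ne(0,1)$, and}
\[ (1-q)\sum_d Q^d\chi_d=\cJ(\mu). \]

{\em Proof.} The first formula follows by iterating Proposition $4$. For the
second, take $(g,n)=(0,1)$ and $\Phi=1/(1-qL_1)$, expanded in $q$. Let $|d|=e>0$.
By (\ref{mu}), $(1-q)\chi_d-\mu_d$ is the coefficient of $Q^d$ in $F^{e-1}(0)$.
The corrections $\epsilon^1,\dots,\epsilon^{e-1}$ have degree $<e$. So by
Proposition $4$ it is also the coefficient of $Q^d$ in
$F^0(\mu^{(1)}+\dots+\mu^{(e-1)})$. The remaining terms of $\mu$ do not
affect this coefficient, since $X_{0,2,0}$ is empty. \qed

\medskip

In particular $\chi_d$ is rational, and $\mu_d$ is the Laurent polynomial part
of $(1-q)\chi_d$.

\medskip

{\bf Remark.} If $Y$ is a complete intersection, the structure sheaf of $\GQ$
itself satisfies (V1)--(V3). For this choice $\chi_d$ is the familiar
$q$-hypergeometric coefficient, and Proposition $5$ is the corresponding case of
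the theorem of \cite{ZZ}.

\section{From quasimaps to arcs}

{\bf 4.1.} Take $\cV=\cO^\vir$. Theorems $1$ and $2$ follow from Propositions $3$
and $5$ together with the next statement.

\medskip

{\bf Proposition 6.} {\em The summands of $I_d$ are Laurent polynomials, and
their sum converges in $K(X)((q))$ to $\chi_d$.}

\medskip

{\em Proof.} For $d=0$ there is nothing to prove. Let $d\ne0$, and restrict the
constructions of Sections $1$ and $2$ to the curve $(\CC P^1,\infty)$. The chart
of $Z_d$ given by $H$ is $\ev^{-1}(X_H)$. The divisors $D_h$ are given by monic
polynomials $w_h(\z)$.

Let $\cS_H\subset\cZ_H$ be the closed subscheme where every $w_h$ is a power of
$\z$ and each $y_i$ is divisible by $\z^{d_i}$. It is the arc space of $X_H$.
Normalize $y$ by $x_i(y_i)=w_{x_i}$. Then the ideal $\m_H$ of $\cS_H$ is
generated by the non-leading coefficients of the $w_h$ and by the coefficients of
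the remainders of $y_i$ modulo $w_{x_i}$. These are finitely many functions of
{\em positive} weight.

For $H\subset H'$, the preimage of $\cS_H$ is $\cS_{H'}$. Indeed, on this
preimage each $w_{h'}$ is divisible by a power of $\z$ equal to its degree. By
Lemma $1$, the families $\m^j=(\m_H^j)$ are therefore compatible. So are the
quotients $\cG_j=\m^j/\m^{j+1}$, which glue to finitely presented
$\CC^*$-equivariant sheaves on the arc space $\cS$ of $X$. The proof now has
three steps.

(a) {\em The class of $\cG_j$.} Let $y$ be an arc in $Y$ over a ring with a
nilpotent ideal. Suppose that modulo this ideal $y=\z^du$, with $u(0)\in Y^\circ$
lying over $X_H$. By Weierstrass preparation, $h(y)$ is uniquely the product of a
unit and a monic polynomial $w_h$ congruent to a power of $\z$. The $w_h$-adic
and $\z$-adic completions coincide. So the formal neighbourhood of the locus of
such arcs $\z^du$ is a $T[[\z]]$-torsor over the formal neighbourhood of $\cS_H$
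in $\cZ_H$, and the two ideals correspond. Thus, where $u(0)\in Y^\circ$, the
module $\m_d^j/\m_d^{j+1}$ is the pull-back of $\cG_j$.

The sheaf $\cG_j$ comes from a jet space of finite order, which is an iterated
affine bundle over $X$. Its equivariant class is therefore pulled back from some
$\gamma_j\in K(X)[q^{\pm1}]$. This $\gamma_j$ is the class of the derived
restriction of $\cG_j$ to the constant arcs. Hence
$[\m_d^j/\m_d^{j+1}]=\Gamma\,\gamma_j$.

(b) {\em The character of $\cG_j^\vir$.} Multiplication by $\z^d$ maps
$X_H\times\CC P^1$ to the fibre of $\cY_H$ over the point where all $w_h$ are
powers of $\z$. It is an isomorphism off $\z=0$. On sections it induces a square
\[ \begin{array}{ccc} X_H&\longrightarrow&\cS_H\\ \downarrow&&\downarrow\\
\ev^{-1}(X_H)&\longrightarrow&\cZ_H^\der.\end{array} \]
The square is Cartesian on classical truncations, since a polynomial of degree
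$\le d_i$ which is divisible by $\z^{d_i}$ is a monomial. By the computation
(\ref{cot}), the horizontal maps have the same cotangent complex. So the square
is Cartesian. It follows that $\cG_j^\vir$ is the direct image of the derived
restriction of $\cG_j$ to the constant arcs. Its character is $\gamma_j$.

(c) {\em Convergence.} The Rees algebra $\bigoplus_j\m_H^j$ is the flat pull-back
of a finitely generated algebra over some $N_a$. By Proposition $2$, its pull-back
to the virtual chart of $Z_d$ is locally a finite Koszul complex over a
Noetherian algebra. It therefore has finitely many cohomology modules, each
finitely generated over the zeroth one. The zeroth one is generated by the
functions on $Z_d$, which have weight $\ge0$, and by elements of Rees degree $1$
and weight $\ge1$. Finitely many $X_H$ cover $X$. So there is a constant $j_0$
such that all weights of $(\m^j)^\vir$ are at least $j-j_0$.

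The triangles $(\m^{j+1})^\vir\to(\m^j)^\vir\to\cG_j^\vir$ now give
$\chi_d=\sum_j\gamma_j=I_d$. \qed

\medskip

{\bf 4.2.} We turn to cohomology. Put $q=e^{-\h}$ and $\deg\h=1$, and grade
$H^{\mathrm{even}}(X)$ by half the usual degree. With $\psi=c_1(L)$, the small
cohomological $J$-function is
\[ J^H=1+\sum_{d\ne0}Q^d\,\ev_*\frac{[X_{0,1,d}]^\vir}{\h(\h-\psi)}. \]

{\bf Corollary 1.} {\em Suppose that $c_1(X)=-\sum a_i\,c_1(P_i)$ with integers
$a_i\ge1$, and put $\deg Q_i=a_i$. Then $\operatorname{ch}I$ has no terms of
negative degree. Its part of degree $0$ is $e^{\kappa/\h}J^H$, where $\kappa$ is
a linear combination of those $Q_i$ for which $a_i=1$. In particular, it is
$J^H$ if all $a_i\ge2$.}

\medskip

{\em Proof.} By \cite[Theorem 1(i)]{G2}, the expansion of $\cJ(\mu)$ at $q=1$ is
a value of the {\em fake} $J$-function. This means that it has the form
(\ref{J}) with three changes. The input is some power series $\sigma$ in $q-1$
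which vanishes at $Q=0$. Taking invariants is replaced by dividing by $k!$. The
push-forward is replaced by the Riemann--Roch integral against the virtual
fundamental class.

Every term of $\operatorname{ch}\sigma$ has degree $\ge1$, and the part of
degree $1$ is a scalar $\kappa$ of the stated form. The virtual dimension of
$X_{0,1+k,d}$ is $\dim X+\deg Q^d+k-2$. So after division by $1-q$, every term
has degree $\ge0$. To obtain the part of degree $0$, replace $\sigma$ by
$\kappa$, the Todd classes by $1$, and $1-q$, $1-qL$ by $\h$, $\h-\psi$. The
result is the cohomological $J$-function at the input $\kappa\cdot1$. By the
string equation it equals $e^{\kappa/\h}J^H$. \qed

\medskip

{\bf 4.3. Example: flag manifolds.} Suppose that a group $G$ acts linearly on
the spaces $V_i$ and transitively on $X$. Then $G[[\z]]$ preserves $\m_d$ and
acts transitively on $\cS$, so the sheaves $\cG_j$ are locally free. By steps (b)
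and (c), the complex $\cO^\vir$ on $Z_d$ is then concentrated in degree $0$.
Hence {\em $I_d$ is the character of the ring of functions on the classical
scheme of polynomial arcs of degree $d$.}

Characters of this kind, for the Pl\"ucker embedding, are computed in \cite{BF}
and lead to the Toda lattice of \cite{GL}. Theorem $1$ needs no information on
the singularities of these schemes. Such information matters only when one wants
to show that $\mu=0$.

\medskip

{\bf 4.4. Example: a Segre embedding.} Let
$X=\CC P^1\times\CC P^2\subset\CC P^5$. Its cone consists of the $2\times3$
matrices of rank $\le1$, and is not a local complete intersection. The fibre of
$Z_1$ over a point consists of the matrices
\[ \begin{pmatrix}\z+a&b_1&b_2\\ c&m_1&m_2\end{pmatrix} \]
whose $2\times2$ minors vanish for all $\z$. The equations are $m_1=m_2=0$ and
$cb_1=cb_2=0$. By Section $4.3$,
\[ (1-q)I_1=\Sym_q\Omega_{\CC P^1}+\Sym_q\Omega_{\CC P^2}-1. \]
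The first two terms are the contributions $\ev_*(1-qL)^{-1}$ of the two families
of lines on $X$. The last term is $\mu_1=-1$, in agreement with Theorem $1$.

\section{Generalization to arbitrary inputs}

{\bf 5.1.} Choose finitely generated $\ZZ^r$-graded $A$-modules $M_1,\dots,M_s$,
integers $b_1,\dots,b_s$, and new variables $R_1,\dots,R_s$. For
$k=(k_1,\dots,k_s)$, introduce points $\z_{a,l}$ of the formal disc, where
$1\le l\le k_a$. Each of them is a variable of weight $1$.

Evaluation of the arc at $\z_{a,l}$ is a homomorphism from $A$ to the ring of
power series in all these variables over $A_\infty$. Extend the scalars in $M_a$
along it, take the ordinary tensor product over all $(a,l)$, and pass to the
invariants of $\prod S_{k_a}$. Call the result $\cM_k$. Elements of $M_a$ of
degree $\lambda\in\ZZ^r$ are given the weight $\sum\lambda_id_i$.

Let $\n$ be the ideal generated by $\m_d$ and by the elementary symmetric
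polynomials in each of the $s$ groups of variables. Put
\[ I^M=\sum_{d,k}Q^dR^k\,q^{\sum k_ab_a}
\sum_{j\ge0}\frac{[\n^j\cM_k/\n^{j+1}\cM_k]}{\Gamma}. \]

{\bf Theorem 3.} {\em Theorem $1$ holds for $I^M$. That is,
$(1-q)I^M=\cJ(\mu^M)$, where $1-q+\mu^M$ is the Laurent polynomial part of
$(1-q)I^M$. Moreover,}
\[ \mu^M\equiv\sum_a R_a\,q^{b_a}[M_a]\quad\bmod\ (Q)+(R)^2. \]

{\em Proof.} Regard $X$ as embedded in $\Pi\times(\CC P^0)^s$, with the $R_a$ as
the additional Novikov variables. A quasimap now carries $s$ further divisors
$D_a$, of degrees $k_a$, whose points are base points. Stable maps are unchanged.

Let $\cZ'_H\to\cZ_H$ be the finite flat cover which orders the points of each
$D_a$. Each ordered point gives an evaluation map $\cZ'_H\to[Y/T]$. Take the
ordinary pull-back of $M_a$ by this map, and twist it by the $b_a$-th power of
the cotangent line to the curve at that point. Form the ordinary tensor product
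over all the points, push it down to $\cZ_H$, and take invariants. This gives a
compatible family $\cF_H$.

Put $\cV=\cF^\vir$. It satisfies (V1) by Section $2.2$. It satisfies (V2) because
$\cF_H=\cO$ when the $D_a$ are empty. In the local coordinates of Section $1.2$,
$\cF_H$ is pulled back from an exterior product of modules on the local models
for $\Af^1$. So it is flat over $\GM$ and factors over the pieces of a glued
curve, and (V3) follows as before. Thus Proposition $5$ applies to $\cV$.

The proof of Proposition $6$ applies to the filtration $\m^j\cF$, with its Rees
module in step (c). In step (a), an arc in the $a$-th additional factor of the
cone is a unit times the monic equation of $D_a$. The unit is removed by the
action of the corresponding factor of the torus. The coefficients of the equation
are, up to sign, the elementary symmetric polynomials in the $\z_{a,l}$. The
cotangent line at such a point has weight $1$. Hence the characters of $\cV$ are
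the coefficients of $I^M$.

Finally, for $d=0$ and a single point $\z_{a,1}$, the $j$-th graded piece has
class $q^j[M_a]\,\Gamma$. So the coefficient of $R_a$ in $I^M$ is
$q^{b_a}[M_a]/(1-q)$. \qed

\medskip

{\bf 5.2. Corollary 2.} {\em The Hilbert--Samuel series $I^M$ determine, by a
triangular recursion, all genus $0$ permutation-equivariant quantum K-invariants
of $X$ with inputs in $K(X)[q^{\pm1}]$.}

\medskip

{\em Proof.} The classes $q^b[M]$ span $K(X)[q^{\pm1}]$. By the rule for
substituting sums in (\ref{F}), it suffices to find the correlators with $k_a$
permutable inputs $q^{b_a}[M_a]$, for all choices of the data.

The series $\mu^M$ is read off from $I^M$. Consider the coefficient of $Q^dR^k$
in the identity $(1-q)I^M=\cJ(\mu^M)$. It contains the required correlator of
degree $d$ exactly once. Every other correlator in it involves a term of $\mu^M$
from the ideal $(Q)+(R)^2$. Such a correlator has smaller $|d|$, or has the same
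$d$ and fewer inputs. Induction on the pair $(|d|,\sum k_a)$, ordered
lexicographically, completes the proof. \qed

\medskip

The invariants here are summed over the curve classes of given degrees $d_i$.
To separate numerical classes, choose the embedding so that the $P_i$ span the
N\'eron--Severi group of $X$ over $\mathbb Q$.

\end{document}
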